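\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\les}{\lesssim}
\newcommand{\gts}{\gtrsim}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\app}{v_{\mathrm{app}}}

\title[Minimal mass blow-up for DNLS]{Existence and classification of minimal mass blow-up solutions for the derivative nonlinear Schr\"odinger equation}
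\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the mass-critical derivative nonlinear Schr\"odinger equation on the line, in the whole non-integrable range where the effective quintic term is focusing. Solutions with mass below an explicit number $M_*$ are known to be global. We prove that finite time blow-up occurs at mass exactly $M_*$. Modulo symmetries, the solutions we construct form a one-parameter family. Those with positive momentum concentrate at a point at the rate $(T-t)^{-2/3}$. The one with zero momentum concentrates at spatial infinity at the rate $(T-t)^{-1}$. Conversely, an $H^1$ solution of mass $M_*$ that blows up in finite time belongs to this family if its momentum is zero or if it does not escape to infinity. We also obtain blow-up on nonvanishing backgrounds.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the formation of singularities for the derivative nonlinear Schr\"odinger equation
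\begin{equation}\label{eq0}
i\p_tv+\p_x^2v=i\lambda|v|^2\p_xv+i\mu v^2\p_x\bar v-\nu|v|^4v,\qquad x\in\R,
\end{equation}
with real constants $\lambda\ne\mu$ and $\nu$. For $\nu=0$ this is the family for which Molinet and Tanaka \cite{MT} built local solutions around bounded backgrounds. That family is integrable when $\lambda=2\mu$ or $\mu=0$. For other coefficients, it is natural to ask whether solutions can break down, how much mass this takes, and what the first singular solutions are.

\subsection{Gauge Transformation}
The function $u=v\exp(-\frac{i\mu}2\int_{-\infty}^x|v|^2)$ solves
\[
i\p_tu+\p_x^2u=i(\lambda-\mu)|u|^2\p_xu-b|u|^4u,\qquad b:=\nu+\tfrac14\mu(\lambda-2\mu).
\]
We assume throughout that $b>0$. For $\nu=0$ this means $\mu(\lambda-2\mu)>0$, a region whose boundary consists of the two integrable cases. After a gauge transformation, multiplication by a constant and possibly a reflection, \eqref{eq0} becomes
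\begin{equation}\label{eq1}
\p_tv=F(v):=i\p_x^2v-2a\p_x(|v|^2v)+\tfrac{3i}4(1-a^2)|v|^4v,
\end{equation}
where $a=(1+\frac{16b}{3(\lambda-\mu)^2})^{-1/2}\in(0,1)$. These changes are locally bi-Lipschitz on $H^1$, so we state the results for \eqref{eq1}. In terms of $u=\mathcal G(v):=v\exp(ia\int_{-\infty}^x|v|^2)$, the equation reads
\begin{equation}\label{equ}
i\p_tu+\p_x^2u+2ia|u|^2\p_xu+\tfrac34(1-a^2)|u|^4u=0.
\end{equation}

\subsection{Settings}
Put $\rho=|u|^2$, $j=\IM(\bar u\p_xu)$ and $Du=\p_xu+\frac{ia}2\rho u$. The mass, momentum and energy are
\[
M(v)=\int\rho,\qquad P(v)=-\int j,\qquad E(v)=\int\Big(\frac12|Du|^2-\frac18\rho^3\Big).
\]
The Cauchy problem is locally well-posed in $H^1$, higher regularity persists, these quantities are conserved, and $\|\p_xv\|_{L^2}\to\infty$ at a finite maximal time \cite{O96}.

For $c>0$ and $\om_*:=\om-c^2/4>0$ there is a soliton $e^{i\om t}Q(x-ct)$, given by
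\begin{equation}\label{sol}
\begin{gathered}
Q=\sqrt R\,e^{i(cy-3am)/2},\qquad m(y)=\int_0^yR,\\
R(y)=\frac{2\sqrt{\om_*}\sin m_0}{\cosh(2\sqrt{\om_*}y)+\cos m_0},\qquad
\cot m_0=-\frac{ac}{2\sqrt{\om_*}},\quad \frac\pi2<m_0<\pi.
\end{gathered}
\end{equation}
Direct integration gives
\begin{equation}\label{ints}
\begin{gathered}
\int R=2m_0,\qquad\int R^2=4\sqrt{\om_*}(1-m_0\cot m_0),\\
P(Q)=2a\sqrt{\om_*}-(1-a^2)cm_0.
\end{gathered}
\end{equation}
In particular $\p_cP(Q)<0$ at fixed $\om$. From now on we fix the parameters by $\om_*=1$ and $P(Q)=0$, that is,
\[
-m_0\cot m_0=\frac{a^2}{1-a^2},\qquad\text{and we set}\quad M_*:=M(Q)=2m_0.
\]
This $Q$ is called the \textit{degenerate soliton}. It is a critical point of the action $\cS=E+\frac c2P+\frac\om2M$, and scaling shows that $E(Q)=0$.

\subsection{Previous Results on Global Existence and Blow-up}
For $b=0$, Wu \cite{W15} proved global existence below the mass of the algebraic soliton. Using integrability, Bahouri and Perelman \cite{BP} removed the mass restriction in $H^{1/2}$, and Harrop-Griffiths, Killip, Ntekoume and Vi\c san \cite{HKNV} reached $L^2$. Thus there is no blow-up on the line when $b=0$. A virial argument does give blow-up on the half-line \cite{W13}, but it needs the sign of a term $\int x|v|^4$, which is lost on the line.

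For $b>0$, Hayashi \cite[Theorem 1.4]{H21} proved that $H^1$ solutions are global and bounded if $M<M_*$, or if $M=M_*$ and $P<0$. He conjectured that this mass condition is sharp. Ohta \cite{O14} had found that $Q$ separates the stable solitons from the unstable ones, and Fukaya and Hayashi \cite{FH} proved that $Q$ itself is unstable. We know of no published proof of finite time blow-up for \eqref{eq1} on the line.

For the mass-critical Schr\"odinger equation without derivative, the pseudo-conformal symmetry gives a minimal mass blow-up solution, and Merle \cite{M93} proved that it is unique up to symmetries. Results of this type without that symmetry are due to Rapha\"el and Szeftel \cite{RS} for an inhomogeneous equation, and to Martel, Merle and Rapha\"el \cite{MMR} for the critical KdV equation. The equation \eqref{eq1} has neither pseudo-conformal nor Galilean symmetry.

\subsection{Main Results, Difficulties and Strategy}
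We call a pair $(E,P)\in\R^2$ \textit{admissible} if $P>0$, or if $P=0$ and $E>0$. The constant $\sigma=\sigma(a)>0$ below is defined in Lemma \ref{lem_ker}.

\begin{thm}\label{thm1}
For every admissible $(E,P)$ there is an $H^1$ solution $S_{E,P}$ to \eqref{eq1}, with mass $M_*$, energy $E$ and momentum $P$, which blows up as $t\uparrow0$. There are functions $L,\xi,\gamma$ such that
\[
L(t)^{1/2}e^{-i\gamma(t)}S_{E,P}\big(t,\xi(t)+L(t)\,\cdot\big)\to Q\quad\text{in }H^1.
\]
Up to factors $1+o(1)$, they satisfy
\begin{itemize}
\item $L(t)=(9cP/4\sigma)^{1/3}|t|^{2/3}$ and $\xi(t)=-3c|t|/L(t)$ when $P>0$;
\item $L(t)=(2E/\sigma)^{1/2}|t|$ and $\xi(t)=c(\sigma/2E)^{1/2}\log(1/|t|)$ when $P=0$.
\end{itemize}
\end{thm}

Hence, for every $b>0$, Hayashi's mass threshold is sharp and is attained, and his condition $P<0$ at the threshold is optimal. Our second result is the converse. It assumes no weighted norm and no information on the blow-up rate.

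\begin{thm}\label{thm2}
Let $v$ be an $H^1$ solution to \eqref{eq1} with $M(v)=M_*$ which blows up as $t\uparrow T<\infty$. Then $(E,P)=(E(v),P(v))$ is admissible. If $P>0$, assume that $v(t)$ does not tend to $0$ in $L^2_{\rm loc}(\R)$ as $t\uparrow T$. Then there are $\gamma_0,x_0\in\R$ such that
\[
v(t,x)=e^{i\gamma_0}S_{E,P}(t-T,x-x_0).
\]
\end{thm}

\begin{rem}
Modulo symmetries, the solutions $S_{E,P}$ are indexed by $E/P^2\in(-\infty,+\infty]$. In contrast with \cite{M93}, there is a continuum of them, they have two different rates, and their energy can be negative.
\end{rem}

\begin{rem}
Theorem \ref{thm2} leaves one case of finite time blow-up open: $P>0$ with all of the mass running off to $+\infty$. We do not know whether this can happen. We also do not treat growth in infinite time, or the range $b<0$.
\end{rem}

The same singularity can form under nonvanishing boundary conditions.

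\begin{thm}\label{thm3}
Let $P>0$. Let $\psi$ be a solution to \eqref{eq1} on $[t_1,0]\times\R$, bounded together with all its derivatives, such that $\psi(0,\cdot)$ vanishes to infinite order at $x=0$. Then for $t<0$ close to $0$ there is a solution $v(t)\in\psi(t)+H^2$ such that $\|v(t)-\psi(t)-S_{E,P}(t)\|_{H^2}=O(|t|^K)$ for every $K$.
\end{thm}

The main difficulty is Theorem \ref{thm2}. Conservation laws keep the rescaled solution near $Q$, but they allow the radiation to be as large as the deformation that drives the collapse. Since the soliton moves, the radiation contributes with both signs to the virial identity centered at the soliton. So this identity does not prevent the scale from oscillating.

We instead use the mass of the radiation. We build a quadratic form that is equivalent to this mass, is conserved by the linearized flow, and is scale invariant up to a localized term. A local decay estimate shows that this form is almost conserved up to the blow-up time, where it vanishes. Local decay requires the absence of eigenvalues and resonances. We prove this for every $a$, without numerics, through an explicit transformation in the mass coordinate. A convexity argument away from the blow-up point then rules out oscillations.

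Several ideas come from earlier work. The joint use of the momentum and the $L^4$ norm is due to Wu \cite{W15}. Solving backward from a flat error, also on a background, follows Bourgain and Wang \cite{BW}. Passing to a transformed linearized problem follows \cite{CGNT,Ma22}. The Cauchy--Schwarz bound on the variance goes back to Merle \cite{M93} and Banica \cite{Ba}. As in \cite{RS}, we first obtain sharp asymptotics and then uniqueness.

\subsection{Plan of This Paper}
Section \ref{sec2} contains notation and basic estimates, and Section \ref{sec3} treats the linearized operator. We construct approximate solutions in Section \ref{sec4} and estimate differences near them in Section \ref{sec5}. Section \ref{sec6} gives the a priori estimates for a minimal blow-up solution. The theorems are proved in Section \ref{sec7}.

\section{Notation and Basic Estimates}\label{sec2}

\subsection{Notation}
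Function spaces are real vector spaces unless complexified. We write $\LR{f,g}=\RE\int\bar fg$, $\|f\|=\|f\|_{L^2}$, $\LR y=(1+y^2)^{1/2}$, $\La=\frac12+y\p_y$, and
\[
\|f\|_X=\|\LR y^{-2}f\|,\qquad\|f\|_{X^{-1}}=\|\LR y^{-3}f\|_{H^{-1}}.
\]
Thus $\p_y$ and $\La$ map $X$ to $X^{-1}$. A quantity is \textit{flat} in a small parameter $h$, written $O(h^\infty)$, if it is $O(h^K)$ for every $K$. For Schwartz functions this refers to every seminorm.

If $v=L^{-1/2}e^{i\gamma}w(s,y)$ with $y=(x-\xi)/L$ and $ds=L^{-2}dt$, then \eqref{eq1} becomes
\begin{equation}\label{frame}
w_s=F(w)-i\gamma_sw+\frac{\xi_s}Lw'+\frac{L_s}L\La w.
\end{equation}
When a quadratic form is differentiated along such an equation, the contribution of $\La$ is the derivative of the form under dilations. For our forms this is bounded on $L^2$, so no decay is needed. For instance, $\LR{\e,\La\e}=0$.

\subsection{Basic Estimates}
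We write $\cS''$ for the Hessian of $\cS$ at $Q$.

\begin{lem}\label{lem_var}
{\rm(i)} If $\LR{f,Q}=\LR{f,|Q|^2Q}=0$, then
\[
\cS''(f,f)\gts\operatorname{dist}_{H^1}(f,\spn\{iQ,Q'\})^2.
\]
{\rm(ii)} Let $v\in H^1$ with $M(v)=M_*$, and put $L=\|Q\|_{L^4}^4/\|v\|_{L^4}^4$. Then $\delta:=L^2E(v)+\frac c2LP(v)\ge0$. If $\delta$ is small, then
\[
\inf_{\gamma,\xi}\|L^{1/2}e^{-i\gamma}v(\xi+L\,\cdot)-Q\|_{H^1}^2\les\delta.
\]
\end{lem}

\begin{proof}
By scaling we take $L=1$, so that $\delta=\cS(v)-\cS(Q)$. For $\varphi=u\exp(-\frac{icx}2+\frac{ia}2\int_{-\infty}^x\rho)$ we have
\[
\cS(v)=I(\varphi):=\int\frac12|\varphi'|^2+\frac12|\varphi|^2+\frac{ac}4|\varphi|^4-\frac18|\varphi|^6,
\]
and $\Phi=\sqrt R$ is a critical point of $I$. Regard $\rho$ as a function of the mass coordinate $m=\int_{-\infty}^x\rho-m_0$. Then $\rho\in H^1_0(-m_0,m_0)$ and
\[
I(|\varphi|)=\frac18\int(\rho_m^2-\rho^2+2ac\rho+4)\,dm.
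\]
In its own mass coordinate, $R$ satisfies
\begin{equation}\label{Rm}
R_{mm}+R=ac,\qquad R_m^2=4+2acR-R^2.
\end{equation}
The function $r=\rho-R$ has mean zero because the $L^4$ norms agree. Wirtinger's inequality for period $2m_0$ gives
\[
\delta\ge I(|\varphi|)-I(\Phi)=\frac18\int(r_m^2-r^2)\,dm\ge\frac18\Big(1-\frac{m_0^2}{\pi^2}\Big)\int r_m^2\,dm.
\]

Suppose that $\delta_n\to0$, and translate so that $m_n(0)=0$. Since $m_n'=\rho_n(m_n)$ and $\rho_n\to R$ uniformly in $m$, we get $|\varphi_n|\to\Phi$ locally uniformly, hence in $L^2$. Also $\|\varphi_n'\|\to\|\Phi'\|$. So a subsequence converges in $H^1$ to some $e^{i\gamma}\Phi$.

It remains to prove (i), since Taylor's formula then gives (ii). On imaginary directions, $I''(\Phi)$ is nonnegative with kernel $i\Phi$, because $\Phi>0$. On real directions orthogonal to $\Phi$ and $\Phi^3$ it is nonnegative by minimality. A null vector $f$ there satisfies $I''(\Phi)f\in\spn\{\Phi,\Phi^3\}$. Modulo $\Phi'$, it is therefore tangent to the two-parameter family \eqref{sol}. By \eqref{ints}, $\int R$ and $\int R^2$ are local coordinates on this family, so $f\in\R\Phi'$. Coercivity follows because $I''(\Phi)$ is a compact perturbation of the $H^1$ inner product.
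\end{proof}

The divergence form of \eqref{eq1} lets us compare a rough solution with a regular one in $L^2$.

\begin{lem}\label{lem_dif}
Let $w,\tilde w$ lie in a bounded subset of $W^{1,\infty}$, and let $\e\in H^1$ with $\|\e\|_{L^\infty}\le1$. Then $f=F(w+\e)-F(w)-F'(\tilde w)\e$ can be written as $f=f_1'+f_2$, with
\begin{gather*}
|f_1|+|f_2|\les(|w-\tilde w|+|\e|)|\e|,\\
|\LR{f,\e}|\les\int\big(|w-\tilde w|+|w'-\tilde w'|+(|w|+|w'|)|\e|\big)|\e|^2.
\end{gather*}
For $f=(F'(w)-F'(\tilde w))\e$ the same bounds hold without the terms of highest degree in $\e$.
\end{lem}

\begin{proof}
The first bound is immediate. Since $g(v)=|v|^2v$ is a gradient,
\[
\LR{\p_y(g(w+\e)-g(w)),\e}=\LR{g(w+\e)-g(w)-g'(w)\e,\,w'}.
\]
The quintic term contributes a multiple of $\int(|w+\e|^4-|w|^4)\IM(\bar\e w)$. It suffices to subtract the quadratic parts of these expressions, evaluated at $\tilde w$.
\end{proof}

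\section{The Linearized Operator}\label{sec3}

Let $\cL=F'(Q)+c\p_y-i\om$ and $G=e^{iam-icy/2}\mathcal G'(Q)$. Explicitly, $Gf$ is a smooth unimodular function times
\begin{equation}\label{G}
f+2iaQ\int_{-\infty}^y\RE(\bar Qf).
\end{equation}
The map \eqref{G} is inverted by changing the sign of $a$, so $G^{\pm1}$ are bounded on $L^2$, $H^{\pm1}$, $X$ and $X^{-1}$. The operator $\mathcal G'(Q)$ conjugates $\cL$ to the linearization of the Hamiltonian equation \eqref{equ}, and the exponential factor removes the first order terms. Therefore
\begin{equation}\label{conj}
G\cL G^{-1}=\cL_0+V,\qquad\cL_0=-i(1-\p_y^2),\qquad Ve=iV_1e+iV_2\bar e,
\end{equation}
where $V_1$ is real and $V_1,V_2$ decay exponentially with all derivatives. With $\Om(f,g)=\IM\int\overline{Gf}\,Gg$, we have at $Q$
\begin{equation}\label{sympl}
\cS''(f,g)=\Om(\cL f,g),\qquad dM(f)=2\Om(f,iQ),\qquad dP(f)=-2\Om(f,Q').
\end{equation}

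\subsection{Generalized Kernel}

\begin{lem}\label{lem_ker}
There are Schwartz functions $Y_1,Y_2,Y_3$ with
\[
\cL Y_1=\La Q,\qquad\cL Y_2=-Q',\qquad\cL Y_3=Y_1,
\]
such that $dM(Y_1)=dP(Y_1)=0$ and $\sigma:=\cS''(Y_1,Y_1)>0$. The map $(dM,dP)$ is invertible on $\spn\{Y_2,Y_3\}$. Set
\[
\cN_0=\spn\{iQ,Q',\La Q\},\qquad\cN=\cN_0\oplus\spn\{Y_1,Y_2,Y_3\}.
\]
The form $\Om$ vanishes on $\cN_0$ and pairs it nondegenerately with $\spn\{Y_j\}$. On the $\Om$-orthogonal complement $\cN^\perp$, the operator $\cL$ is invertible, also in the Schwartz class, and $\cS''(f,f)\sim\|f\|_{H^1}^2$.
\end{lem}

\begin{proof}
By \eqref{conj}, the solutions of $(\cL_0+V)e=0$ that decay at $+\infty$ form a space of dimension two. So $\ker\cL=\spn\{iQ,Q'\}$, and $\cL f=g$ is solvable exactly when $dM(g)=dP(g)=0$. This holds for $g=\La Q$ because $P(Q)=0$.

Up to a constant phase, the involution $u\mapsto\overline{u(-\cdot)}$ fixes $\mathcal G(Q)$. It preserves $M,P,E$ and the $L^4$ norm, and it reverses $\Om$. So $Y_1$ can be chosen odd for this involution. Then $dM(Y_1)=dP(Y_1)=0$, which gives $Y_3$, and Lemma \ref{lem_var}(i) gives $\sigma>0$. We take $Y_2=\p_cQ$ at fixed $\om$.

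By scaling, $n:=\cL\La Q=2i\om Q-cQ'$. By \eqref{sympl}, $\Om$ vanishes on $\cN_0$, and
\begin{gather*}
\Om(n,Y_1)=\Om(n,Y_2)=\Om(Q',Y_1)=0,\\
\Om(n,Y_3)=-\sigma,\qquad\Om(Q',Y_2)=\tfrac12\p_cP(Q)\ne0,\qquad\Om(\La Q,Y_1)=\sigma.
\end{gather*}
The pairing is thus triangular and nondegenerate, and the invertibility statements follow.

Finally let $f\in\cN^\perp$. Adding a multiple of $\La Q$ to $f$ does not change $\cS''(f,f)$, and we can choose it so that Lemma \ref{lem_var}(i) applies. Hence $\cS''(f,f)\gts\operatorname{dist}_{H^1}(f,\cN_0)^2\gts\|f\|_{H^1}^2$.
\end{proof}

We denote by $\Pi$ the projection onto $\cN^\perp$ along $\cN$.

\subsection{Absence of Eigenvalues and Resonances}

\begin{prop}\label{prop_spec}
Let $\tau\in\R\setminus\{0\}$, and let $e$ solve the complexified equation $(\cL_0+V)e=-i\tau e$. If $e\in L^2$, or if $|\tau|=1$ and $e$ is bounded, then $e=0$.
\end{prop}

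\begin{proof}
\underline{Step 1. The transformed problem.}
For a nonvanishing solution $u$ to \eqref{equ}, put $w=2j/\rho+a\rho$. Then
\[
\rho_t+(\rho w)_x=0,\qquad w_t+ww_x=2\Big(\frac{(\sqrt\rho)_{xx}}{\sqrt\rho}\Big)_x+3\rho\rho_x-2a(\rho w)_x.
\]
The operators $D_t=\p_t+w\p_x$ and $\p_m=\rho^{-1}\p_x$ commute. With
\[
\mathcal A=\rho^2(\rho_{mm}+\rho-aw),\qquad\mathcal B=\rho^2w_m,
\]
the system becomes $D_t\rho=-\mathcal B$ and $D_tw=\mathcal A_m-a\mathcal B$. Consequently
\[
D_t(\rho^{-2}\mathcal A)=-\mathcal B_{mm}-a\mathcal A_m-(1-a^2)\mathcal B,\qquad
D_t(\rho^{-2}\mathcal B)=\mathcal A_{mm}-a\mathcal B_m.
\]
Both $\mathcal A$ and $\mathcal B$ vanish on every soliton. So, in the frame of our soliton, their first variations $A,B$ solve the last two equations with $\rho=R$ and $D_t=\p_s$. Set
\[
\zeta=R^{-1/2}e^{iam/2}(A+iB)=:\mathcal Te.
\]
By \eqref{Rm}, $R^{3/2}\p_m^2(R^{1/2}\zeta)=\zeta''-(1+\frac14R^2)\zeta$, where primes are derivatives in $y$. We obtain
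\begin{equation}\label{dar}
i\p_s\zeta=-\zeta''+\zeta-U\zeta+2Ue^{iam}\bar\zeta,\qquad U=\tfrac14(1-a^2)R^2.
\end{equation}

The map $\mathcal T$ is a second order differential operator with bounded coefficients. Its leading coefficient has modulus $2$, since the top order part of $\mathcal A+i\mathcal B$ is $2\rho(\log u)_{xx}$. So its kernel has dimension four. It is therefore $G(\cN_0\oplus\R Y_2)$, the tangent space to the solitons, on which $\cL_0+V$ is nilpotent. It thus suffices to prove $\mathcal Te=0$. Note also that $\zeta_0=\mathcal TGY_1$ is a nonzero Schwartz stationary solution of \eqref{dar}.

We may assume $\tau>0$. The components $(p,q)$ of the complexified $\mathcal Te$ solve
\begin{equation}\label{pq}
\begin{aligned}
-p''+(1-\tau-U)p+2Ue^{iam}q&=0,\\
-q''+(1+\tau-U)q+2Ue^{-iam}p&=0.
\end{aligned}
\end{equation}
Here $q$ and $p'$ decay exponentially, and so does $p$ unless $\tau=1$.

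\noindent\underline{Step 2. Bounds on the potential.}
By \eqref{ints} and the choice of $m_0$, we have $\int U=1$. Since $\cos m_0<0$, the ratio of $U$ to the probability density $\operatorname{sech}^2(2y)$ decreases in $|y|$. So $H(y)=\int_{-\infty}^yU$ satisfies $1-H(y)\le\frac12(1-\tanh2y)$ for $y\ge0$, and
\begin{equation}\label{mom}
\int_0^\infty yU\,dy\le\frac{\log2}4<\frac15,\qquad\int_\R H(1-H)\,dy\le\frac14.
\end{equation}
We will also use $\int|q'|^2+k^2|q|^2\ge2k\|q\|_{L^\infty}^2\ge2k\int U|q|^2$.

\noindent\underline{Step 3. The case $0<\tau\le1$.}
Let $\mathfrak q_\tau$ be the Hermitian form of \eqref{pq}. Suppose $(p,q)\ne0$. This pair is in the kernel of $\mathfrak q_\tau$, and $\mathfrak q_\tau$ vanishes at $(\zeta_0,\bar\zeta_0)$. So $\mathfrak q_\tau$ vanishes on their two-dimensional span, which contains a nonzero pair $(p_1,q_1)$ with $p_1(0)=0$. By \eqref{mom}, $\int|p_1'|^2\ge\frac4{\log2}\int U|p_1|^2$. Hence
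\[
0\ge\int U\Big(\big(\tfrac4{\log2}-1\big)|p_1|^2-4|p_1||q_1|+|q_1|^2\Big).
\]
This is impossible, as $4/\log2>5$.

\noindent\underline{Step 4. The case $\tau>1$.}
Integrating the first equation from $-\infty$ gives
\[
|p(y)|\le\int_{-\infty}^y(y-y')U(y')\big(|p(y')|+2\|q\|_{L^\infty}\big)dy'.
\]
By iteration, $\int U|p|\le2\|q\|_{L^\infty}\sum_{n\ge1}I_n$, where
\begin{align*}
I_n&=\int_{y_0<\dots<y_n}\prod_{l=0}^nU(y_l)\prod_{l=1}^n(y_l-y_{l-1})\\
&=\int_{t_1<\dots<t_n}H(t_1)\big(1-H(t_n)\big)\prod_{l=1}^{n-1}\big(H(t_{l+1})-H(t_l)\big).
\end{align*}
Since $H(t')-H(t)\le H(t')(1-H(t))$, \eqref{mom} gives $I_n\le4^{-n}/n!$. Pairing the second equation of \eqref{pq} with $q$, we find
\[
(2\sqrt2-1)\|q\|_{L^\infty}^2\le2\|q\|_{L^\infty}\int U|p|\le4(e^{1/4}-1)\|q\|_{L^\infty}^2.
\]
The left constant exceeds $1.8$ and the right one is below $1.2$. So $q=0$, and then $p=0$.
\end{proof}

\subsection{A Conserved Norm}

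\begin{prop}\label{prop_N}
There is a symmetric bilinear form $N(f,g)=\LR{f,g}+B(f,g)$ on $L^2$ such that, with $N(f):=N(f,f)$,
\begin{gather*}
N(f)\sim\|\Pi f\|^2,\qquad N(f,n)=0\quad(n\in\cN),\qquad N(f,\cL f)=0\quad(f\in H^1),\\
|B(f,g)|\les\|f\|_X\|g\|_{X^{-1}}.
\end{gather*}
\end{prop}

\begin{proof}
On $\cN^\perp\cap H^1$ with the inner product $\cS''$, the operator $\cL^{-1}$ is bounded and skew-adjoint by \eqref{sympl}. Define $N(f,g)=\cS''(|\cL|^{-1}\Pi f,\Pi g)$. Since $\|\cL^{-1}f\|_{H^1}\sim\|f\|_{H^{-1}}$ on $\cN^\perp$, interpolation gives the equivalence of norms. The two identities are clear.

By \eqref{G}, $\LR{Gf,Gg}-\LR{f,g}$ obeys the bound required of $B$. So we may conjugate by $G$ and assume $\cL=\cL_0+V$. For real $t$, let $\mathcal R=(t-\cL)^{-1}\Pi$, which is uniformly bounded on $L^2$, and let $\mathcal R_0=(t-\cL_0)^{-1}$. Then
\[
N(f,g)=\frac1\pi\,\mathrm{p.v.}\!\int_\R\Om(\mathcal Rf,g)\,dt,\qquad
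\mathcal R=\mathcal R_0\Pi+\mathcal R_0V(\Pi+\mathcal RV)\mathcal R_0.
\]
The first term contributes $\LR{\Pi f,g}$, and $1-\Pi$ has a Schwartz kernel. In the second term, $V(\Pi+\mathcal RV)$ absorbs any polynomial weight on either side. With polynomial weights, $\mathcal R_0$ has norm $O(\LR t^{-1})$ on $L^2$ and $O(\LR t^{-1/2})$ from $H^{-1}$ to $L^2$. The integral therefore converges, with the stated bound.
\end{proof}

\subsection{Local Decay}

\begin{prop}\label{prop_loc}
Let $\e\in C(\R;H^1\cap\cN^\perp)$ have compact support in $s$ and satisfy $\e_s=\cL\e+\kappa(s)\La\e+f$ with $|\kappa|\le1$. Then
\[
\int\|\e\|_X^2\,ds\les\int\big(|\kappa|\|\e\|^2+\|f\|_{H^{-1}}\|\e\|+\|f\|_{H^{-1}}^2\big)ds.
\]
\end{prop}

\begin{proof}
Set $e=G\e$, $\eta=(1+\p_y)^{-1}e$, $\phi=\arctan y$ and $\mathcal I(e)=\int\phi\IM(\bar\eta\eta')$. The derivative of $\mathcal I$ in the direction $(\cL_0+V)e$ is
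\[
\cM(e)=\int2\phi'|\eta'|^2-\tfrac12\phi'''|\eta|^2+\phi\IM(\bar g\eta'+\bar\eta g'),\qquad g=(1+\p_y)^{-1}Ve.
\]
Let $\|e\|_*^2=\int\LR y^{-2}|\eta'|^2+\LR y^{-4}|\eta|^2\gts\|e\|_X^2$. We have $\phi'''\le6\LR y^{-4}$. Hardy's inequality gives $\int y^{-2}|\eta'|^2\ge\frac94\int y^{-4}|\eta|^2$ on half-lines, up to a boundary term. Hence $\cM$ is the sum of a form equivalent to $\|\cdot\|_*^2$ and a weakly continuous form.

We claim that, for $\tau\in\R$ and complexified $e\in G\cN^\perp$,
\begin{equation}\label{coer}
C^{-1}\|e\|_*^2\le\cM(e)+C\|(\cL_0+V+i\tau)e\|_{X^{-1}}^2.
\end{equation}
Otherwise there are $e_n,\tau_n$ with $\|e_n\|_*=1$, $\limsup\cM(e_n)\le0$ and $(\cL_0+V+i\tau_n)e_n\to0$ in $X^{-1}$. Along a subsequence $e_n\rightharpoonup e$. By the structure of $\cM$, we have $e\ne0$ and $\cM(e)\le0$. It follows that $\tau_n$ is bounded, and $e$ is a tempered solution of $(\cL_0+V)e=-i\tau e$ satisfying the orthogonality conditions.

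If $|\tau|<1$, then $e$ decays, contradicting Proposition \ref{prop_spec} or Lemma \ref{lem_ker}. So let $\tau=1+k^2$, the case $\tau\le-1$ being symmetric. The components $(p,q)$ of $\eta$ are such that $q$ and $p''+k^2p$ decay exponentially. For the real solution $pe^{-i\tau s}+\bar qe^{i\tau s}$, average over a period the identity
\[
\p_s\IM(\bar\eta\eta')+\big(2|\eta'|^2-\tfrac12(|\eta|^2)''\big)'=\IM(\bar g\eta'+\bar\eta g').
\]
After multiplication by $\phi$ and integration, only boundary terms remain:
\[
\cM(e)=\frac\pi2\sum_\pm\lim_{y\to\pm\infty}\big(|p'|^2+k^2|p|^2\big).
\]
Thus $e$ decays if $k\ne0$, and is bounded if $k=0$. This contradicts Proposition \ref{prop_spec} and proves \eqref{coer}.

By Plancherel's theorem in $s$,
\[
C^{-1}\int\|\e\|_X^2\le\int\cM(e)+C\int\|\kappa\La\e+f\|_{X^{-1}}^2.
\]
Moreover $\int\cM(e)=-\int d\mathcal I(e)\,G(\kappa\La\e+f)$. The contribution of $f$ is $O(\|f\|_{H^{-1}}\|\e\|)$. The operator $G\La G^{-1}-\La-icy/2$ is bounded on $L^2$. The derivatives of $\mathcal I$ along $\La e$ and $iye$ are $O(\|e\|^2)$, because $\phi$ and $y\phi'$ are bounded, as are the commutators of $(1+\p_y)^{-1}$ with $\La$ and $y$. This proves the estimate.
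\end{proof}

\section{Approximate Solutions}\label{sec4}

\begin{lem}\label{lem_W}
For $z\in\R^3$ near $0$ there are smooth functions $W(z)$, with values in the Schwartz class, $\om(z),c(z),\beta(z)\in\R$ and $Z(z)\in\R^3$ such that
\begin{equation}\label{prof}
F(W)=i\om(z)W-c(z)W'+\beta(z)\La W+Z(z)\cdot\p_zW+\Psi(z),
\end{equation}
with $\Psi=O(|z|^\infty)$. Up to $O(|z|^2)$,
\[
W=Q+\sum z_jY_j,\quad\om(z)=\om,\quad c(z)=c+z_2,\quad\beta(z)=z_1,\quad Z=(z_3,0,0).
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem_ker}, the displayed terms solve \eqref{prof} to first order. At order $k\ge2$ the homogeneous Taylor terms must satisfy
\[
(\cL-z_3\p_{z_1})W_k-\big(i\om_kQ-c_kQ'+\beta_k\La Q+Z_k\cdot(Y_1,Y_2,Y_3)\big)=g_k,
\]
where $g_k$ depends only on lower order terms. We take $W_k$ with values in $\cN^\perp$. The $\cN$ component of the equation determines $\om_k,c_k,\beta_k,Z_k$. The $\cN^\perp$ component is solvable, because $\cL$ is invertible there and commutes with $z_3\p_{z_1}$, which is nilpotent on polynomials of degree $k$. Borel's lemma sums the formal series.
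\end{proof}

The differentials of $M,P,E$ at $W$ annihilate $F(W)$, $iW$ and $W'$. Applying them to \eqref{prof}, we see that
\begin{equation}\label{cons}
Z\cdot\p_zM(W),\qquad(Z\cdot\p_z+\beta)P(W),\qquad(Z\cdot\p_z+2\beta)E(W)
\end{equation}
are flat in $|z|$.

For an admissible pair $(E,P)$ we use the small parameter
\[
h=L^{1/2}\quad\text{if }P>0,\qquad h=L\quad\text{if }P=0.
\]
We set $\beta_0=(cP/\sigma)^{1/2}$ in the first case and $\beta_0=(2E/\sigma)^{1/2}$ in the second. Consider the equations
\begin{equation}\label{curve}
M(W(z))=M_*,\qquad P(W(z))=LP,\qquad E(W(z))=L^2E.
\end{equation}
By Lemma \ref{lem_ker}, the first two determine $(z_2,z_3)=O(z_1^2+LP)$ as a smooth function of $(z_1,LP)$. The third then reads $\cS(W)-\cS(Q)=L^2E+\frac c2LP$. After division by $h^2$, this is the smooth equation $(z_1/h)^2=\beta_0^2+O(h)$. So there is a smooth solution
\[
z(h)=(\beta_0h,0,0)+O(h^2).
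\]
The Jacobian of the left sides of \eqref{curve} has an inverse of size $O(1/h)$ near it. In particular, if $z=O(h)$ solves \eqref{curve} up to flat errors and $\beta(z)>0$, then $z=z(h)+O(h^\infty)$.

Differentiating \eqref{curve} and using \eqref{cons}, we find that $-\beta L\p_Lz-Z$ is flat along this curve. Define $L,\xi,\gamma$ by
\[
L_s=-\beta(z(h))L,\qquad\xi_s=c(z(h))L,\qquad\gamma_s=\om(z(h)),\qquad dt=L^2ds.
\]
Then $h\sim1/s$ as $s\to\infty$, and $t$ has a finite limit, which we take to be $0$. If $P>0$, then $\xi$ also has a finite limit, which we take to be $0$. Integrating $L_t=-\beta/L$ and $\xi_t=c(z)/L$ gives the asymptotics in Theorem \ref{thm1}. The function
\[
\app(t,x)=L^{-1/2}e^{i\gamma}W(z(h))\Big(\frac{x-\xi}L\Big)
\]
has mass $M_*$, momentum $P$ and energy $E$. Its rescaled profile solves \eqref{frame} up to a flat error.

\section{Estimate for the Difference}\label{sec5}

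In this section we use the variables $(s,y)$ of $\app$, and we set
\[
\cL(s)=F'(W)-i\om(z)+c(z)\p_y-\beta(z)\La.
\]

\begin{prop}\label{prop_dif}
There are $k_0,s_0,C$ with the following property. Let $J\subset[s_0,\infty)$ be a closed interval, and let $\e\in C(J;H^1)$ satisfy
\[
\e_s=\cL(s)\e+f,\qquad\|f\|_{H^{-1}}\le g(s),\qquad|\LR{f,\e}|\le g(s)\|\e\|.
\]
Assume that $\e$ vanishes at the right endpoint of $J$, or that $J$ is unbounded and $\|\e\|=O(s^{-\infty})$. Then for all $k\ge0$,
\[
\sup_Js^k\|\e\|\le C\sup_Js^{k+k_0}g.
\]
\end{prop}

\begin{proof}
By the symmetries of \eqref{eq1}, the functions
\[
n_1=iW,\qquad n_2=L^{-1}W',\qquad n_3=L^{-2}F(W)
\]
solve $n_s=\cL(s)n$ up to flat errors. The functionals
\[
\ell_1=dM(W),\qquad\ell_2=L^{-1}dP(W),\qquad\ell_3=L^{-2}dE(W)
\]
annihilate them. Differentiating the identity $dI(v)F(v)=0$ for $I=M,P,E$ gives
\begin{equation}\label{ell}
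|\p_s(\ell_j(\e))|\les s^4\tilde g,\qquad\tilde g:=g+O(s^{-\infty})\|\e\|.
\end{equation}

Since $Z(z(h))=O(h^2)$, \eqref{prof} shows that $\spn\{n_j\}$ has a basis within $O(1/s)$ of $iQ,Q',\La Q$. So we can write
\[
\e=\sum\alpha_jn_j+\tilde\e,\qquad\Om(\tilde\e,Y_j)=0\quad(j=1,2,3),
\]
with both parts $O(\|\e\|)$. Then $\tilde\e_s=\cL(s)\tilde\e-n+f+O(s^{-\infty}\|\e\|)$, where $n=\sum(\p_s\alpha_j)n_j$. The orthogonality conditions give
\begin{equation}\label{alpha}
\|n\|+s^{-1}|\p_s\alpha|\les\|\tilde\e\|+\tilde g.
\end{equation}
The functionals $dM(W)$, $dP(W)$ and $\beta^{-1}d\cS(W)$ converge to $dM(Q)$, $dP(Q)$ and $\cS''(Y_1,\cdot)$. By \eqref{sympl}, these limits are the $\Om$-pairings with a basis of $\cN_0$. Therefore
\[
\|\tilde\e\|^2\les N(\tilde\e)+s^2\sum|\ell_j(\e)|^2.
\]

We now differentiate $N(\tilde\e)$. By Proposition \ref{prop_N} and Lemma \ref{lem_dif}, we have $|N(\tilde\e,\cL(s)\tilde\e)|\les s^{-1}\|\tilde\e\|^2$. Since $N$ annihilates $\cN_0$, we have $|N(\tilde\e,n)|\les s^{-1}\|\tilde\e\|\|n\|$. Since $\e-\tilde\e$ is smooth, $|N(\tilde\e,f)|\les g\|\e\|$. Thus
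\[
|\p_sN(\tilde\e)|\le\frac{C_0}sN(\tilde\e)+Cs\sum|\ell_j(\e)|^2+C\tilde g\|\e\|.
\]
Take $k_0\ge C_0+20$, and let $A=\sup s^k\|\e\|$ and $\Gamma=\sup s^{k+k_0}\tilde g$. Integrating \eqref{ell} and the last inequality from the right endpoint, we get
\[
\|\tilde\e\|^2\les\Gamma(A+\Gamma)s^{1-2k-k_0}.
\]
Integrating \eqref{alpha} and using $\|n_j\|\les s^4$, we obtain $A^2\les\Gamma(A+\Gamma)$, with a constant independent of $k$. So $A\les\Gamma$. For large $s_0$, the flat part of $\tilde g$ is absorbed by the left side.
\end{proof}

\section{A Priori Estimates at Minimal Mass}\label{sec6}

In this section $v$ is as in Theorem \ref{thm2}. We show that it has the same asymptotic expansion as one of the approximate solutions.

\subsection{Modulation}
Since $\|v\|_{L^6}^6\le\|v\|_{L^4}^4\|v\|\,\|Du\|$, conservation of energy forces $\|v(t)\|_{L^4}\to\infty$. Lemma \ref{lem_var}(ii) then shows that $P>0$ or $P=0\le E$. If $P=E=0$, the same lemma shows that $v$ is a soliton, which is global. So $(E,P)$ is admissible.

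By Lemmas \ref{lem_var} and \ref{lem_ker} and the implicit function theorem, for $t$ near $T$ there are $C^1$ parameters $L,\xi,\gamma,z$ such that the function $w$ in \eqref{frame} satisfies
\begin{equation}\label{dec}
w=W(z)+\e,\qquad\e\in\cN^\perp,\qquad|z|+\|\e\|_{H^1}\les h\to0.
\end{equation}
Here $h$ is related to $L$ as in Section \ref{sec4}. We have $\e_s=\cL\e+\frac{L_s}L\La\e+f$, where
\begin{align*}
f&=\mathrm{Mod}+\Psi+\big(\tfrac{\xi_s}L-c\big)\e'-i(\gamma_s-\om)\e+\big[F(W+\e)-F(W)-F'(Q)\e\big],\\
\mathrm{Mod}&=i(\om(z)-\gamma_s)W-\big(c(z)-\tfrac{\xi_s}L\big)W'+\big(\beta+\tfrac{L_s}L\big)\La W+(Z-z_s)\cdot\p_zW.
\end{align*}
Let $\mathbf m$ be the vector of the six coefficients in $\mathrm{Mod}$. Projecting onto $\cN$ and using Lemma \ref{lem_dif}, we get
\begin{equation}\label{mod}
|\mathbf m|\les h\|\e\|_X+O(h^\infty),\qquad\|f\|_{H^{-1}}\les h\|\e\|+O(h^\infty).
\end{equation}
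In particular $|L_s/L|\les h$ and $\xi_s=(c+O(h))L$.

The terms $\La\e$, $\e'$ and $i\e$ do not change $\|\e\|$, so they enter $\p_sN(\e)$ only through $B$. Proposition \ref{prop_N} and Lemma \ref{lem_dif} therefore give a bound by the local norm alone:
\begin{equation}\label{Ns}
|\p_sN(\e)|\les h\|\e\|_X^2+O(h^\infty).
\end{equation}
Finally,
\begin{equation}\label{fin}
\int h^2\,ds<\infty.
\end{equation}
For $P=0$ this is just $T<\infty$. For $P>0$ we have $h^2ds\sim d\xi$, and $\xi$ is bounded, because otherwise \eqref{dec} would give $v(t)\to0$ in $L^2_{\rm loc}$.

\subsection{Estimate for the Radiation}
We do not yet know that $h$ is monotone, so we set $\bar h(t)=\sup_{t'\ge t}h(t')$.

\begin{prop}\label{prop_rad}
We have $\|\e\|+|\mathbf m|=O(\bar h^\infty)$.
\end{prop}

\begin{proof}
Introduce the slow time $d\varsigma=h\,ds$. Since $|\p_\varsigma\log h|\les1$ and $h\to0$, we have $\varsigma\to\infty$. For large integers $l$, let $h_l,\bar h_l$ be the values at $\varsigma=l$, and let $d_l=\sup_{\varsigma\ge l}\|\e\|^2$. The interval $J_l=\{l\le\varsigma\le l+1\}$ has length $\sim1/h_l$ in $s$. So \eqref{fin} says that $\sum h_l<\infty$.

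Apply Proposition \ref{prop_loc} to $\e$ times a cutoff that equals $1$ on $J_l$ and is supported in $J_{l-1}\cup J_l\cup J_{l+1}$. The cutoff has derivative $O(h_l)$. By \eqref{mod}, for every $K$,
\[
\int_{J_l}\|\e\|_X^2\,ds\les d_{l-1}+h_l^K.
\]
By \eqref{Ns}, the variation of $N(\e)$ on $J_l$ is $\les h_l(d_{l-1}+h_l^K)$. Since $N(\e)\sim\|\e\|^2\to0$, summation gives
\[
d_l\le\delta_l(d_{l-1}+\bar h_l^K),\qquad\delta_l=C_K\sum_{l'\ge l}h_{l'}\to0.
\]
As $\bar h_{l-1}\les\bar h_l$, the sequence $d_l/\bar h_l^K$ is bounded. The bound on $\mathbf m$ follows from \eqref{mod}.
\end{proof}

Conservation of mass and momentum now gives
\begin{equation}\label{MP}
M(W)=M_*+O(\bar h^\infty),\qquad P(W)=LP+O(\bar h^\infty).
\end{equation}
We cannot argue in the same way for the energy, since $\e$ might carry energy at very high frequencies. Instead we follow $E_c=L^{-2}E(W)$, which by \eqref{cons} satisfies
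\begin{equation}\label{Ec}
|\p_sE_c|\le L^{-2}O(\bar h^\infty).
\end{equation}

\subsection{Monotonicity of the Scale}

\begin{prop}\label{prop_mon}
For $t$ near $T$ we have $h=\bar h$ and $\beta\gts h^2$. If $P=0$, then also $E_c\gts h^2$.
\end{prop}

\begin{proof}
Call $t$ a \textit{record time} if $h(t)=\bar h(t)$. Such times accumulate at $T$. It suffices to prove the lower bounds at record times near $T$. Indeed, $L_s<0$ at all such times by Proposition \ref{prop_rad}. If some $t$ near $T$ were not a record time, the maximum of $L$ on $[t,T)$ would be attained at a later record time, where $L_s=0$.

\noindent\underline{Case 1: $P=0$.}
Start from a record time, with $h=h_0$, and let $J$ be the interval until $h$ first equals $h_0/2$. By \eqref{fin}, its length in $s$ is $o(h_0^{-2})$. On $J$, \eqref{MP} gives $(z_2,z_3)=O(z_1^2)+O(h_0^\infty)$, and so
\[
h^2E_c=\cS(W)-\cS(Q)+O(h_0^\infty)=\tfrac\sigma2\beta^2(1+O(h_0))+O(h_0^\infty).
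\]
Since $\int_J\beta\,ds=\log2+O(h_0^\infty)$, we have $\beta\ge h_0^2$ somewhere on $J$. By \eqref{Ec}, $E_c\gts h_0^2$ on all of $J$. So $\beta$ cannot vanish on $J$, and $\beta\gts h_0^2$ there.

\noindent\underline{Case 2: $P>0$.}
Translate so that $\xi(t)\uparrow0$, and put $\theta=T-t$. From $|\p_tL^2|\les h$ we get $L^2\les\theta$. On $\{|x|\ge\frac12\}$, Proposition \ref{prop_rad} and \eqref{dec} give
\begin{equation}\label{out}
\|u\|_{L^2}=O(\theta^\infty),\qquad\|u\|_{L^\infty}\les1,\qquad\|Du\|_{L^2}\les L^{-1/2}.
\end{equation}
We use the local conservation laws
\begin{equation}\label{laws}
\rho_t+2\p_x\IM(\bar uDu)=0,\qquad j_t+\p_x\big(2|Du|^2-\tfrac12\rho^3-\tfrac12\rho_{xx}\big)=0.
\end{equation}
Let $\chi$ be a smooth convex function that vanishes on $[-\frac12,\frac12]$ and equals $|x|-1$ for $|x|\ge2$. For $\chi_n=\min(\chi,n)$ we have $|\p_t\|\chi_nu\||\le2\|\chi_n'Du\|\les L^{-1/2}$, and $\|\chi_nu\|\to0$ as $t\to T$. Let $n\to\infty$. By \eqref{fin},
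\begin{equation}\label{var}
\mathcal V:=\|\chi u\|^2\les\theta\int_t^TL^{-1}dt'=o(\theta).
\end{equation}
In particular the variance is finite, so \eqref{laws} may be tested against the weights below.

We first improve \eqref{var}. Let $\mathcal J=\int(\chi^2)'j$. By \eqref{out} and \eqref{laws},
\[
\mathcal V_t=2\mathcal J+O(\theta^\infty),\qquad\mathcal J_t=2\int(\chi^2)''|Du|^2+O(\theta^\infty).
\]
Convexity gives $(\chi^2)''\ge2\chi'^2$, and $|\mathcal V_t|\le4\sqrt{\mathcal V}\|\chi'Du\|$. So $\mathcal K=\mathcal J+\mathcal V/\theta$ satisfies
\[
\mathcal K_t\ge\big(2\|\chi'Du\|-\sqrt{\mathcal V}/\theta\big)^2-O(\theta^\infty),\qquad
\p_t(\mathcal V/\theta^2)=2\mathcal K/\theta^2+O(\theta^\infty).
\]
Thus $\mathcal K$ has a limit in $(-\infty,+\infty]$. A positive limit would give $\mathcal V\gts\theta$, contrary to \eqref{var}. Hence $\mathcal K\le O(\theta^\infty)$, and $\mathcal V=O(\theta^2)$. Since $\mathcal J$ is nondecreasing up to a flat error, comparing $\mathcal J(t)$ with its averages on $[t-\theta,t]$ and $[t,T]$ gives $\mathcal J=O(\theta)$.

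By \eqref{laws}, $\p_t\int xj=4E$. So for the bounded weight $\phi=x-\chi\chi'$, which equals $x$ near $0$, we have $\int\phi j=C_1+O(\theta)$ with a constant $C_1$.

We evaluate this integral at a record time. There the contribution of $\e$ is $O(L^{-1}\|\e\|)=O(h^\infty)$, and \eqref{MP} gives $W=Q+\beta Y_1+O(h^2)$. The functional $\int yj$ vanishes at $Q$, and its differential at $Q$ takes the value $2\Om(Y_1,\La Q)=-2\sigma$ on $Y_1$. Therefore
\[
\int\phi j=-2\sigma\beta+|\xi|P+O(h^2).
\]
Letting the record time tend to $T$ shows that $C_1=0$. Hence
\[
2\sigma\beta=|\xi|P+O(\theta+h^2).
\]
At a record time, $|\xi|\sim\int_t^TL^{-1}dt'\ge\theta/L\gg\theta$. Also $|\xi|\gts h$, since $\xi$ advances by that amount in one unit of slow time. We conclude that $\beta\gts h$.
\end{proof}

\section{Proof of the Main Theorems}\label{sec7}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $t_n\uparrow0$, and let $v_n$ be the smooth solution with $v_n(t_n)=\app(t_n)$. Write it as $w=W+\e$ in the variables of $\app$. We work on an interval $[s_*,s_n]\subset[s_0,s_n]$ where
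\begin{equation}\label{boot}
\|\e\|_{H^2}\le s^{-k_0-1}.
\end{equation}

\noindent\underline{Step 1. Estimate in $L^2$.}
By Lemma \ref{lem_dif}, Proposition \ref{prop_dif} applies with $g=Cs^{-k_0-1}\|\e\|+O(s^{-\infty})$. For large $s_0$ this gives $\|\e\|=O(s^{-\infty})$, uniformly in $n$.

\noindent\underline{Step 2. Estimate in $H^2$.}
The equation has the form
\[
\e_s=\cL\e-\beta\La\e+p_1\e'+p_2\bar\e'+f_0,
\]
where $p_1=c(z)-c-4a(|w|^2-|Q|^2)$ is real and $p_2=-2a(w^2-Q^2)$. By \eqref{boot},
\[
\|p_l\|_{W^{1,\infty}}+\|p_l''\|\les s^{-1},\qquad\|f_0\|_{H^2}\les s^{-1}\|\e\|_{H^2}+O(s^{-\infty}).
\]
So $\eta=\cL\e$ solves $\eta_s=\cL\eta-\beta\La\eta+p_1\eta'-p_2\bar\eta'$, up to an error of size $s^{-1}\|\e\|_{H^2}+O(s^{-\infty})$ in $L^2$. In the pairings $\LR{\eta,p_1\eta'}$ and $\LR{\eta,p_2\bar\eta'}$, integration by parts moves the derivative onto $p_l$. Since $\|\e\|_{H^2}^2\sim N(\eta)+\|\e\|^2$, Proposition \ref{prop_N} and Step 1 give
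\[
|\p_sN(\eta)|\les s^{-1}N(\eta)+O(s^{-\infty}).
\]
Integrating from $s_n$, we obtain $\|\e\|_{H^2}=O(s^{-\infty})$, uniformly in $n$. For large $s_0$ this improves \eqref{boot}, so these bounds hold on $[s_0,s_n]$.

\noindent\underline{Step 3. Passage to the limit.}
On compact subintervals of $[t(s_0),0)$, the $v_n$ are bounded in $H^2$ and the $\p_tv_n$ are bounded in $L^2$. A subsequence converges locally uniformly to a solution $S_{E,P}$ with
\begin{equation}\label{flat}
\|S_{E,P}(t)-\app(t)\|_{H^2}=O(|t|^\infty).
\end{equation}
By Lemma \ref{lem_dif} and Gronwall's inequality, it is the solution given by the $H^1$ local theory, and we extend it backward to its maximal interval. By \eqref{flat}, it has the same conserved quantities and asymptotics as $\app$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Admissibility was shown in Section \ref{sec6}.

\noindent\underline{Step 1. Asymptotics.}
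By Proposition \ref{prop_mon}, every error $O(\bar h^\infty)$ is $O(h^\infty)$. By \eqref{Ec} and \eqref{fin}, $E_c=E'+O(h^\infty)$ for some $E'\in\R$. If $P=0$, the bound $E_c\gts h^2$ forces $E'>0$. So $(E',P)$ is admissible, and $z$ solves \eqref{curve} for this pair up to flat errors. Since $\beta>0$, we get $z=z(h)+O(h^\infty)$.

Let $\app$ be the approximate solution for $(E',P)$. Regard $t,\xi,\gamma$ as functions of $L$. Their derivatives differ from those for $\app$ by flat terms, so the functions differ by constants plus flat terms. After a translation in $(t,x)$ and a phase rotation, $\|v(t)-\app(t)\|=O(|t|^\infty)$. The $H^1$ norms grow at most polynomially, so the difference is also flat in $L^\infty$.

\noindent\underline{Step 2. Uniqueness.}
Let $\e$ now denote $v-S_{E',P}$ in the variables of $\app$. Apply Lemma \ref{lem_dif} with $\tilde w=W$ and with $w$ the rescaled $S_{E',P}$. By \eqref{flat} and Step 1, Proposition \ref{prop_dif} applies with $g=O(s^{-\infty})\|\e\|$. For large $s_*$, it gives $\sup_{s\ge s_*}\|\e\|\le\frac12\sup_{s\ge s_*}\|\e\|$. Hence $v=S_{E',P}$, and in particular $E'=E$.
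\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By the equation, $\psi$ vanishes to infinite order in $(t,x)$ at the origin. Let $\tilde\psi=L^{1/2}e^{-i\gamma}\psi(t,\xi+Ly)$. It is $O(1/s)$ in every $W^{k,\infty}$. Since $|\xi|\les|t|^{1/3}$, its product with any bounded family of Schwartz functions is flat. So $W+\tilde\psi$ solves \eqref{frame} up to a flat error.

Replace $F'(W)$ by $F'(W+\tilde\psi)$ in $\cL(s)$. The added term is flat on the $n_j$ and under the $\ell_j$. By Lemma \ref{lem_dif}, it contributes $O(s^{-1}\|\tilde\e\|^2)$ to $\p_sN(\tilde\e)$. Thus Proposition \ref{prop_dif} still holds, with constants depending on $\psi$.

The classical energy method gives local solutions in $\psi+H^k$ for $k\ge2$, which persist while the $H^2$ norm of the perturbation is bounded. We can now repeat the proof of Theorem \ref{thm1} with $w=W+\tilde\psi+\e$, measuring $p_l''$ in $L^2+L^\infty$. This gives a solution with $\|v-\psi-\app\|_{H^2}=O(|t|^\infty)$, and \eqref{flat} completes the proof.
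\end{proof}

\begin{thebibliography}{99}
\bibitem{BP} H. Bahouri and G. Perelman, \textit{Global well-posedness for the derivative nonlinear Schr\"odinger equation}, Invent. Math. 229 (2022).
\bibitem{Ba} V. Banica, \textit{Remarks on the blow-up for the Schr\"odinger equation with critical mass on a plane domain}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3 (2004).
\bibitem{BW} J. Bourgain and W. Wang, \textit{Construction of blowup solutions for the nonlinear Schr\"odinger equation with critical nonlinearity}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (4) 25 (1997).
\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai, \textit{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. 39 (2007).
\bibitem{FH} N. Fukaya and M. Hayashi, \textit{Instability of degenerate solitons for nonlinear Schr\"odinger equations with derivative}, arXiv:2102.13014.
\bibitem{HKNV} B. Harrop-Griffiths, R. Killip, M. Ntekoume and M. Vi\c san, \textit{Global well-posedness for the derivative nonlinear Schr\"odinger equation in $L^2(\R)$}, arXiv:2204.12548.
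\bibitem{H21} M. Hayashi, \textit{Potential well theory for the derivative nonlinear Schr\"odinger equation}, Anal. PDE 14 (2021); arXiv:2011.08066.
\bibitem{Ma22} Y. Martel, \textit{Asymptotic stability of solitary waves for the 1D cubic-quintic Schr\"odinger equation with no internal mode}, Probab. Math. Phys. 3 (2022).
\bibitem{MMR} Y. Martel, F. Merle and P. Rapha\"el, \textit{Blow up for the critical gKdV equation II: minimal mass dynamics}, J. Eur. Math. Soc. 17 (2015).
\bibitem{M93} F. Merle, \textit{Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power}, Duke Math. J. 69 (1993).
\bibitem{MT} L. Molinet and T. Tanaka, \textit{Local well-posedness for the derivative nonlinear Schr\"odinger equation with nonvanishing boundary conditions}, arXiv preprint, 2025.
\bibitem{O14} M. Ohta, \textit{Instability of solitary waves for nonlinear Schr\"odinger equations of derivative type}, SUT J. Math. 50 (2014).
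\bibitem{O96} T. Ozawa, \textit{On the nonlinear Schr\"odinger equations of derivative type}, Indiana Univ. Math. J. 45 (1996).
\bibitem{RS} P. Rapha\"el and J. Szeftel, \textit{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011).
\bibitem{W13} Y. Wu, \textit{Global well-posedness for the nonlinear Schr\"odinger equation with derivative in energy space}, Anal. PDE 6 (2013).
\bibitem{W15} Y. Wu, \textit{Global well-posedness on the derivative nonlinear Schr\"odinger equation}, Anal. PDE 8 (2015).
\end{thebibliography}

\end{document}
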